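\documentclass[a4paper,11pt]{article}

\title{Brin's higher-dimensional Thompson groups~$nV$\\
  are not hyperlinear for large~$n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb}
\usepackage{bm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{theorem}
\usepackage{hyperref}

\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Cant}{\mathfrak{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\swap}[2]{{(#1\;\;#2)}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\qed}{\hspace*{\fill}$\square$}
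\newenvironment{proof}[1][Proof]{%
  \begin{trivlist}
  \item\textsc{#1:}}{\qed\end{trivlist}}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{{\normalfont\theenumi}}

\begin{document}

\maketitle

\begin{abstract}
  Brin's groups~$nV$ are finitely presented infinite simple groups.
  We prove that, for all sufficiently large~$n$, unitary matrices that
  nearly satisfy the defining relations of~$nV$ are nearly the
  identity.  Their Hilbert--Schmidt distance from the identity is at
  most a constant times the error in the relations, and the constant
  does not depend on the size of the matrices.  Hence these groups are
  not hyperlinear and their von Neumann algebras are not Connes
  embeddable.  The proof rests on two general theorems about
  homomorphisms from groups with property~(T) to tracial ultraproducts
  of matrix algebras.
\end{abstract}

\paragraph{Keywords:} higher-dimensional Thompson groups, simple
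groups, presentations, hyperlinear groups, property~(T), Connes
embedding problem

\paragraph{MSC Classification:} 20F65, 20E32, 22D55, 46L10

\section{Introduction}
\label{sec:intro}

The groups~$nV$ were defined by Brin~\cite{Brin-higherdim} as analogues
of Thompson's group~$V$ acting on a product of $n$~Cantor sets.  They
are infinite and simple~\cite{Brin-baker}, finitely
presented~\cite{Brin-presentations,HM} and indeed of
type~$\mathrm{F}_{\infty}$~\cite{FMWZ}.  Quick~\cite{Quick} gave a
presentation that exhibits~$nV$ as a self-similar version of a finite
symmetric group: the generators are transpositions, and the relations
are of Coxeter type together with rules for splitting one transposition
into two.  From this he obtained a presentation with two generators and
$2n^{2}+3n+13$ relations.  It is natural to ask how far the resemblance
to finite groups goes.  By Malcev's theorem, these relations have no
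non-trivial exact solution in matrices.  Our subject is whether they
have approximate solutions.

A group is \emph{sofic} if it can be approximated by permutations in
the normalised Hamming metric, and \emph{hyperlinear} if it can be
approximated by unitary matrices in the normalised Hilbert--Schmidt
metric.  Sofic groups are hyperlinear, and a countable group is
hyperlinear precisely when its von Neumann algebra embeds in an
ultrapower of the hyperfinite $\mathrm{II}_{1}$~factor; see Pestov's
survey~\cite{Pestov}.  The question whether all groups are hyperlinear
is therefore the case of Connes' embedding problem~\cite{Connes} that
concerns groups.  The general problem was answered negatively by Ji,
Natarajan, Vidick, Wright and Yuen~\cite{JNVWY}, by a
complexity-theoretic method that does not supply a group.  In 2026,
OpenAI~\cite{OpenAI} constructed a group that is not sofic.  That
construction uses a subgroup with Kazhdan's property~(T) that is
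conjugate to proper subgroups of itself, and it relies on results of
Kun~\cite{Kun} and Kun--Thom~\cite{KT} about expander graphs.

The groups~$nV$ have an abundance of subgroups that are conjugate into
themselves.  Moreover, Fournier-Facio, Sauer and Schesler have recently
proved that \emph{$nV$~has property~(T) for all sufficiently
large~$n$}~\cite[Theorem~1.1]{FSS}.  We shall show that these two
features rule out every non-trivial approximation of~$nV$ by unitary
matrices.

\subsection{Notation}

Let $\Cant = \{0,1\}^{\mathbb{N}}$.  Following~\cite{Quick}, an
\emph{address}~$\bm{\alpha} = (\alpha_{1},\dots,\alpha_{n})$ is an
$n$-tuple of finite binary words, and $\Gamma(\bm{\alpha})$~is the set
of points of~$\Cant^{n}$ having prefix~$\bm{\alpha}$.  An address such
as $(01,\epsilon,\dots,\epsilon)$, where $\epsilon$~is the empty word,
is abbreviated to~$\bm{01}_{1}$.  An element of~$nV$ carries one finite
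partition of~$\Cant^{n}$ into sets~$\Gamma(\bm{\alpha})$ to another by
replacing prefixes.  The
\emph{transposition}~$\swap{\bm{\alpha}}{\bm{\beta}}$ exchanges two
disjoint sets $\Gamma(\bm{\alpha})$~and~$\Gamma(\bm{\beta})$ in this
way.  The group~$nV$ acts on the right, and $g^{h} = h^{-1}gh$.

We write~$M_{d}$ for the algebra of complex $d \times d$ matrices,
$\Tr$~for its usual trace and $\tr = \Tr/d$.  The operator norm, trace
norm and Hilbert--Schmidt norm are $\norm{x}_{\infty}$, $\norm{x}_{1}$
and $\norm{x}_{2} = \Tr(x^{\ast}x)^{1/2}$.  The last two are \emph{not}
normalised, so that $\norm{e}_{2}^{2} = \Tr e$ is the rank of a
projection~$e$.  For matrices, $[x,y] = xy - yx$.  The indicator
function of~$(\lambda,\infty)$ is~$\chi_{\lambda}$.

Fix a non-principal ultrafilter~$\U$ on~$\mathbb{N}$.  All limits
in~$k$ are taken along~$\U$, and ``for most~$k$'' means for a set
of~$k$ in~$\U$.  The \emph{tracial ultraproduct} $\M = \prod_{\U}
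M_{d_{k}}$ is the algebra of norm-bounded sequences~$(x_{k})$ modulo
those with $\tr(x_{k}^{\ast}x_{k}) \to 0$.  It is a von Neumann algebra
with faithful normal trace $\tau = \lim \tr$, and we put
$\norm{x}_{\tau} = \tau(x^{\ast}x)^{1/2}$.  We use the following
standard facts.  The unit ball of~$\M$ is complete
in~$\norm{\cdot}_{\tau}$.  Unitaries, projections and contractions
in~$\M$ are represented by sequences of matrices of the same kind.  If
$e$~is a non-zero projection, then $e\M e$~is again a tracial
ultraproduct of matrix algebras.

A \emph{model} of a group~$G$ is a homomorphism~$\pi$ from~$G$ to the
unitary group of some such~$\M$.  A countable group is hyperlinear if
it has an injective model.  For $H \leq G$, the commutant of~$\pi(H)$
in~$\M$ is written $\pi(H)' \cap \M$.  We call~$\pi$ \emph{irreducible}
if $\pi(G)' \cap \M = \mathbb{C}$.

Suppose that $G$~has a finite generating set~$S$.  A \emph{relator} is
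any element of the free group~$F(S)$ that is trivial in~$G$.  A
\emph{tuple} is a family $u = (u_{s})_{s \in S}$ of unitary matrices of
the same size, and $w(u)$~is the value at~$u$ of an element~$w$
of~$F(S)$ or of its group algebra.  A non-zero projection~$e$ is
\emph{$\epsilon$-invariant} for~$u$ if
\[
\norm{[u_{s},e]}_{2} \leq \epsilon \norm{e}_{2}
\qquad \text{for all $s \in S$.}
\]
Define
\[
\Delta = \frac{1}{4|S|} \sum_{s \in S} (2 - s - s^{-1})
\qquad\text{and}\qquad \mu = 1 - \Delta.
\]
In any unitary representation, $0 \leq \mu \leq 1$ and $\langle \Delta
v,v \rangle = \frac{1}{4|S|} \sum_{s} \norm{sv-v}^{2}$.  The group~$G$
has \emph{property~(T)} if there is $\kappa \in (0,1]$ such that the
spectrum of~$\Delta$ lies in $\{0\} \cup [\kappa,1]$ in every unitary
representation of~$G$.  Groups with property~(T) are finitely generated
and have finite abelianisation; see~\cite{BHV}.  For such a group, if
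$P$~is the projection onto the fixed vectors, then
\begin{equation}
  \lim_{T \to \infty} \mu^{T}v = Pv
  \qquad\text{and}\qquad
  \norm{v - Pv} \leq \frac{1}{2\sqrt{\kappa}} \,
  \max_{s \in S} \norm{sv - v}.
  \label{eq:T}
\end{equation}

\subsection{Statement of results}

Our main theorem applies to every finite presentation of~$nV$, and in
particular to the two-generator presentation in~\cite{Quick}.

\begin{thm}
  \label{thm:main}
  Suppose that $nV$~has property~(T), as is the case for all
  sufficiently large~$n$.  Then every model of~$nV$ is trivial.
  Moreover, for each finite presentation $\langle S \mid \mathcal{R}
  \rangle$ of~$nV$ there is a constant~$C$ such that
  \begin{equation}
    \max_{s \in S} \norm{u_{s} - 1}_{2} \leq
    C \max_{r \in \mathcal{R}} \norm{r(u) - 1}_{2}
    \label{eq:main}
  \end{equation}
  for every tuple~$u$ of unitary matrices of any size.
\end{thm}

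Inequality~\eqref{eq:main} is unaffected if the norm is normalised.  In
that form it makes sense in any tracial von Neumann algebra, and it
fails for the canonical generators of the von Neumann algebra of~$nV$.

\begin{cor}
  \label{cor:main}
  For all sufficiently large~$n$, the finitely presented simple
  group~$nV$ is not hyperlinear, and its von Neumann algebra does not
  embed in an ultrapower of the hyperfinite $\mathrm{II}_{1}$~factor.
\end{cor}

The same then holds for every countable group containing such an~$nV$,
for example the twisted Brin--Thompson groups~\cite{BZ} with countably
infinitely many coordinates.

The proof has two independent parts, neither of which is specific to
Thompson groups.  The first occupies Sections~\ref{sec:projections}
and~\ref{sec:irreducible}.

\begin{thm}
  \label{thm:irreducible}
  If a group with property~(T) has a non-trivial model, then it has a
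  non-trivial irreducible model.
\end{thm}

For the second part, say that $t \in G$ \emph{compresses} a
subgroup~$H$ if $H^{t} \leq H$.  In a finite-dimensional
representation, the commutants of $H$~and~$H^{t}$ are then nested and
have equal dimension, so they coincide.  In
Section~\ref{sec:commutants} we find a substitute for this dimension
count in an ultraproduct.

\begin{thm}
  \label{thm:commutant}
  Let $H$~be a subgroup of~$G$ that has property~(T), and suppose that
  $G$~is generated by the elements that compress~$H$.  If $\pi$~is an
  irreducible model of~$G$ in~$\M$, then $\pi(G)$~normalises $\pi(H)'
  \cap \M$.
\end{thm}

Section~\ref{sec:nV} combines these results, taking for~$H$ the copy
of~$nV$ supported on one half of~$\Cant^{n}$.

\paragraph{Remarks:} The strategy of playing a compressed Kazhdan
subgroup against property~(T) of the whole group comes
from~\cite{OpenAI}, where it is applied to permutations.
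Theorem~\ref{thm:irreducible} is a weak unitary analogue of Kun's
decomposition theorem~\cite{Kun}, and the idea of repeatedly selecting
a smallest almost invariant piece is his.  Lemma~\ref{lem:spectral} is
a variant of an estimate of Connes~\cite{Connes}, and the
function~$\Psi$ in Section~\ref{sec:irreducible} is a multiple of the
log-determinant divergence studied in~\cite{Sra}.

We also recall reports of further work in 2026 whose texts we have not
been able to consult.  Kun and Thom recast the sofic argument as the
statement that a centraliser is normalised.  Alekseev and Thom asked
whether commutants of Kazhdan groups in~$\M$ are ultraproducts of
subalgebras.  Thom observed that this would give a non-hyperlinear
group, and J.~Liu announced a solution.  We therefore claim no priority
for the bare existence of a non-hyperlinear group, nor for the idea of
proving a normalisation statement.  Nothing below depends on that work,
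and we do not determine the structure of any commutant.  What we offer
is Theorem~\ref{thm:main} for Brin's groups, together with a short
proof by way of Proposition~\ref{prop:selection} and the convexity
argument of Section~\ref{sec:commutants}.

The restriction on~$n$ enters only through~\cite{FSS}, and the
constant~$C$ is not made explicit.  The method says nothing about~$V$
itself, which has the Haagerup property~\cite{Farley} and so has no
infinite subgroup with property~(T).

\section{Almost invariant projections}
\label{sec:projections}

This section contains three preparatory lemmas.  Throughout it, $G$~is
a group with finite generating set~$S$.  We begin by passing from
positive matrices to projections.

If $a$~and~$b$ are self-adjoint matrices, with orthonormal eigenbases
$(v_{i})$~and~$(w_{j})$ and corresponding eigenvalues
$\alpha_{i}$~and~$\beta_{j}$, then the numbers $c_{ij} = |\langle
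v_{i},w_{j} \rangle|^{2}$ form a doubly stochastic matrix.  For any
real functions $f$~and~$g$,
\begin{equation}
  \norm{f(a) - g(b)}_{2}^{2} =
  \sum_{i,j} c_{ij} \, |f(\alpha_{i}) - g(\beta_{j})|^{2}.
  \label{eq:coupling}
\end{equation}

\begin{lemma}
  \label{lem:spectral}
  Let $a \geq 0$ be a matrix with at most~$r$ eigenvalues greater than
  $c \geq 0$, counted with multiplicity.  Then, for every unitary
  matrix~$v$,
  \[
  \int_{c}^{\infty} \norm{[v,\chi_{\lambda}(a)]}_{2}^{2} \, d\lambda
  \leq \sqrt{2r} \, \norm{[v,a]}_{2}.
  \]
\end{lemma}

\begin{proof}
  Apply~\eqref{eq:coupling} with $b = vav^{\ast}$.  The integral is at
  most $\sum c_{ij} |\alpha_{i} - \beta_{j}|$, where the sum is over
  the pairs with $\max(\alpha_{i},\beta_{j}) > c$.  The sum of
  the~$c_{ij}$ over these pairs is at most~$2r$, so the result follows
  from the Cauchy--Schwarz inequality.
\end{proof}

The next lemma produces a model from a sequence of projections.  Their
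ranks may be a vanishing proportion of the size of the matrices.

\begin{lemma}
  \label{lem:restrict}
  Let $u^{(k)}$~be tuples in~$M_{d_{k}}$ and let $p_{k} \in M_{d_{k}}$
  be non-zero projections.  Suppose that
  \[
  \frac{\norm{[u^{(k)}_{s},p_{k}]}_{2}}{\norm{p_{k}}_{2}} \to 0
  \qquad\text{and}\qquad
  \frac{\norm{(w(u^{(k)}) - 1)p_{k}}_{2}}{\norm{p_{k}}_{2}} \to 0
  \]
  for every $s \in S$ and every relator~$w$.  Then $\pi(g) =
  (p_{k}\,g(u^{(k)})\,p_{k})$, for $g \in F(S)$, defines a model
  of~$G$ in $\prod_{\U} p_{k}M_{d_{k}}p_{k}$.
\end{lemma}

\begin{proof}
  The bounded sequences~$(x_{k})$ with $\norm{[x_{k},p_{k}]}_{2} /
  \norm{p_{k}}_{2} \to 0$ form a $\ast$-algebra containing
  each~$(u^{(k)}_{s})$.  Since $\norm{pxyp - pxpyp}_{2} \leq
  \norm{x}_{\infty} \norm{[y,p]}_{2}$, the map $(x_{k}) \mapsto
  (p_{k}x_{k}p_{k})$ is a unital $\ast$-homomorphism from this algebra
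  to the ultraproduct.  By hypothesis it sends every relator to~$1$.
\end{proof}

Property~(T) allows a moderately invariant projection to be replaced by
one that is as nearly invariant as we please.  It is important that
$\gamma$~does not depend on~$\epsilon$ in the following statement.

\begin{lemma}
  \label{lem:improve}
  Suppose that $G$~has property~(T) and put $\gamma =
  \sqrt{\kappa}/20$.  For every $\epsilon > 0$ there are a finite
  set~$\Omega$ of relators and $\delta > 0$ with the following
  property.  If $e$~is a $\gamma$-invariant projection for a tuple~$u$
  and
  \[
  \norm{(w(u) - 1)e}_{2} \leq \delta \norm{e}_{2}
  \qquad\text{for all $w \in \Omega$,}
  \]
  then there is an $\epsilon$-invariant projection~$e'$ for~$u$ with
  $\norm{e - e'}_{2} \leq \norm{e}_{2}/10$.
\end{lemma}

\begin{proof}
  Suppose that this fails for some~$\epsilon$.  Then there are
  tuples~$u^{(k)}$ and $\gamma$-invariant projections~$e_{k}$, none of
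  which admits a suitable~$e'$, such that $\norm{(w(u^{(k)}) -
  1)e_{k}}_{2} / \norm{e_{k}}_{2} \to 0$ for every relator~$w$.  Let
  $F(S)$~act on the Hilbert space $(M_{d_{k}},\norm{\cdot}_{2})$ by
  conjugation through~$u^{(k)}$, and hence on the ultraproduct of these
  Hilbert spaces.  The unit vector $v = (e_{k}/\norm{e_{k}}_{2})$ is
  fixed by every relator.  The relators form a normal subgroup, so the
  closed span of the orbit of~$v$ is a unitary representation of~$G$.
  By~\eqref{eq:T}, $\norm{v - Pv} \leq 1/40$.

  Put $\eta = \epsilon^{2}/(10|S|)$.  For large~$T$, the
  vector~$\mu^{T}v$ is at distance less than~$1/30$ from~$v$ and is
  moved less than~$\eta$ by each generator.  Fix such a~$T$.  Then, for
  most~$k$, the projection $e = e_{k}$ and its image~$a$ under~$\mu^{T}$
  satisfy
  \[
  \norm{a - e}_{2} \leq \norm{e}_{2}/30
  \qquad\text{and}\qquad
  \norm{[u^{(k)}_{s},a]}_{2} \leq \eta \norm{e}_{2}
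  \quad\text{for all $s \in S$.}
  \]
  The matrix~$a$ is an average of unitary conjugates of~$e$.  So it is
  positive, has trace~$\Tr e$, and has at most $3\Tr e$ eigenvalues
  greater than~$1/3$.  By Lemma~\ref{lem:spectral}, there is $\lambda
  \in [1/3,2/3]$ such that $e' = \chi_{\lambda}(a)$ satisfies
  \[
  \sum_{s \in S} \norm{[u^{(k)}_{s},e']}_{2}^{2}
  \leq 3\sqrt{6} \, |S| \, \eta \Tr e \leq 0.8 \, \epsilon^{2} \Tr e.
  \]
  If $\alpha \in \{0,1\}$ and $\beta$~is real, then $|\alpha -
  \chi_{\lambda}(\beta)| \leq 3|\alpha - \beta|$.  Thus
  \eqref{eq:coupling} gives $\norm{e - e'}_{2} \leq 3\norm{e - a}_{2}
  \leq \norm{e}_{2}/10$.  In particular $\Tr e' \geq 0.81 \Tr e$, so
  $e'$~is $\epsilon$-invariant.  This contradicts the choice
  of~$e_{k}$.
\end{proof}

\section{Irreducible models}
\label{sec:irreducible}

We now prove Theorem~\ref{thm:irreducible}.  One would like to restrict
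a tuple to an almost invariant projection of least rank.  However, that
projection might lie in the small part of the space on which the
relations fail.  The next proposition finds a projection that avoids
this part and is still minimal in a useful sense.  It involves no group
theory.  In the application, the matrix~$D$ will record where the
relations fail.

\begin{prop}
  \label{prop:selection}
  Let $u$~be a tuple in~$M_{d}$, let $0 < \epsilon \leq 1$ and let $D
  \in M_{d}$ be positive with $\tr D \leq 1$.  Then there are a non-zero
  projection~$p$ and a matrix~$R$ with $0 \leq R \leq 1$ such that
  \begin{enumerate}
  \item $\sum_{s \in S} \norm{[u_{s},p]}_{2}^{2} \leq 64000 \, |S|
    \sqrt{\epsilon} \, \Tr p$;
  \item $\Tr(pD) \leq 20 \Tr p$;
  \item $\Tr(pR) \geq \frac{1}{3} \Tr p$;
  \item every $\epsilon$-invariant projection~$e$ with $\Tr(eR) \geq
    \frac{1}{10} \Tr e$ satisfies $\Tr e \geq \Tr p$.
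  \end{enumerate}
\end{prop}

\begin{proof}
  \textbf{Step 1: A greedy construction.}  We define a piecewise linear
  path of matrices $B(t) \geq 1$, starting at $B(0) = 1$, and write
  $R(t) = B(t)^{-1}$.  Suppose that the path has been defined up to an
  integer time~$j$.  Call a projection~$q$ \emph{available} at time~$j$
  if it is $\epsilon$-invariant and $\Tr(qR(j)) \geq \frac{1}{10} \Tr
  q$.  If no projection is available, we stop.  Otherwise we choose an
  available projection~$q_{j}$ of least rank and set
  \[
  B(t) = B(j) + (t-j)q_{j} \quad (j \leq t \leq j+1),
  \qquad
  q(t) = q_{j} \quad (j \leq t < j+1).
  \]
  On this interval $B(j) \leq B(t) \leq 2B(j)$, and so $\frac{1}{2}R(j)
  \leq R(t) \leq R(j)$.  Put
  \[
  \rho(t) = R(t)\,q(t)\,R(t).
  \]
  Away from integer times this equals $-dR/dt$.  By the
  Cauchy--Schwarz inequality,
  \[
  \Tr \rho(t) = \norm{R(t)q(t)}_{2}^{2}
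  \geq \frac{\Tr(q(t)R(t))^{2}}{\Tr q(t)} \geq \frac{\Tr q(t)}{400}.
  \]
  As $\Tr R(t)$~starts at~$d$ and remains positive, the construction
  stops at some time~$J$, and
  \begin{equation}
    W := \int_{0}^{J} \Tr q(t) \, dt \leq 400d.
    \label{eq:volume}
  \end{equation}
  The identity matrix is $\epsilon$-invariant but is not available at
  time~$J$.  Hence $\Tr R(J)^{2} \leq \Tr R(J) < d/10$, and we obtain
  \begin{equation}
    \int_{0}^{J} \rho \, dt = 1 - R(J) \leq 1,
    \qquad
    \int_{0}^{J} \Tr(\rho R) \, dt =
    \tfrac{1}{2} \bigl( d - \Tr R(J)^{2} \bigr) \geq 0.45 \, d.
    \label{eq:mass}
  \end{equation}

  \textbf{Step 2: The matrices~$\rho(t)$ are almost invariant on
  average.}  Fix $s \in S$ and write $\tilde{x} = u_{s}xu_{s}^{\ast}$
  for any matrix~$x$.  We omit the variable~$t$.  Define
  \[
  \Psi = 2 \log\det \frac{B + \tilde{B}}{2} - \log\det B -
  \log\det \tilde{B}.
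  \]
  Then $\Psi(0) = 0$, and $\Psi \geq 0$ because $\log\det$ is concave
  on positive definite matrices.  With $N = 2(B + \tilde{B})^{-1}$,
  \begin{equation}
    \frac{d\Psi}{dt} = -\Tr \bigl( q(R + \tilde{R} - 2N) \bigr)
    + \Tr \bigl( (\tilde{q} - q)(N - \tilde{R}) \bigr).
    \label{eq:derivative}
  \end{equation}
  Put $\Sigma = R + \tilde{R}$ and $E = R - \tilde{R}$.  Since $\Sigma
  = \tilde{R}(B + \tilde{B})R$, we have
  \[
  2N = 4R\,\Sigma^{-1}\tilde{R} = (\Sigma + E)\Sigma^{-1}(\Sigma - E)
  = \Sigma - E\,\Sigma^{-1}E.
  \]
  As $\Sigma \leq 2$, the first term on the right
  of~\eqref{eq:derivative} is at most $-\frac{1}{2}
  \norm{Eq}_{2}^{2}$.  For the second term, both $N$~and~$\tilde{R}$
  lie between $0$~and~$1$, so $\norm{N - \tilde{R}}_{\infty} \leq 1$.
  Also $\tilde{q} - q$ has rank at most $2\Tr q$, so
  \[
  \norm{\tilde{q} - q}_{1} \leq \sqrt{2\Tr q} \,
  \norm{\tilde{q} - q}_{2} \leq \sqrt{2} \, \epsilon \Tr q.
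  \]
  Integrating~\eqref{eq:derivative} and using $\Psi(J) \geq 0$ now
  gives $\int_{0}^{J} \norm{Eq}_{2}^{2} \, dt \leq 3\epsilon W$.

  Let $\xi = Rq$, so that $\rho = \xi\xi^{\ast}$ and
  $\norm{\xi}_{\infty} \leq 1$.  Then $\xi - \tilde{\xi} = Eq +
  \tilde{R}(q - \tilde{q})$, whence
  \begin{equation}
    \int_{0}^{J} \norm{[u_{s},\rho]}_{2}^{2} \, dt
    \leq 4 \int_{0}^{J} \norm{\xi - \tilde{\xi}}_{2}^{2} \, dt
    \leq 8(3\epsilon + \epsilon^{2})W \leq 32\,\epsilon W.
    \label{eq:rho}
  \end{equation}

  \textbf{Step 3: Choosing the projection.}  For $0 \leq t < J$ and
  $\lambda > 0$, let $p_{t,\lambda} = \chi_{\lambda}(\rho(t))$.  Its
  rank is at most $\Tr q(t)$, and $\int_{0}^{\infty} p_{t,\lambda} \,
  d\lambda = \rho(t)$.  Apply Lemma~\ref{lem:spectral} with $c = 0$,
  followed by the Cauchy--Schwarz inequality, \eqref{eq:rho}
  and~\eqref{eq:volume}.  For each $s \in S$ this yields
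  \[
  \iint \norm{[u_{s},p_{t,\lambda}]}_{2}^{2} \, d\lambda \, dt
  \leq \sqrt{2W} \sqrt{32\,\epsilon W} \leq 3200 \sqrt{\epsilon} \, d.
  \]
  For a projection~$p$, define
  \[
  \theta(p) = \frac{1}{3200 \, |S| \sqrt{\epsilon}} \sum_{s \in S}
  \norm{[u_{s},p]}_{2}^{2} + \Tr(pD).
  \]
  By the last estimate and~\eqref{eq:mass}, $\iint
  \theta(p_{t,\lambda}) \leq d + \Tr D \leq 2d$.  Using~\eqref{eq:mass}
  once more,
  \[
  \iint \Bigl( \Tr \bigl( p_{t,\lambda}R(t) \bigr) - \tfrac{1}{3} \Tr
  p_{t,\lambda} - \tfrac{1}{20} \theta(p_{t,\lambda}) \Bigr) \,
  d\lambda \, dt \geq \bigl( 0.45 - \tfrac{1}{3} - 0.1 \bigr) d > 0.
  \]
  Choose $(t,\lambda)$ at which the integrand is positive.  Put $p =
  p_{t,\lambda}$ and $R = R(j)$, where $j = \lfloor t \rfloor$.  Then
  $p \neq 0$ and $\theta(p) \leq 20 \Tr p$, which gives (i)~and~(ii).
  Part~(iii) holds since $R \geq R(t)$.  Finally, a projection~$e$ as
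  in~(iv) was available at time~$j$, so $\Tr e \geq \Tr q_{j} \geq \Tr
  p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irreducible}]
  Let $G$~have property~(T) and let $\pi_{0}$~be a non-trivial model.
  The projection onto the kernel of~$\pi_{0}(\Delta)$ is the projection
  onto the vectors fixed by~$G$.  It commutes with~$\pi_{0}(G)$ and is
  not~$1$.  Restricting to its complement, we may assume that
  $\pi_{0}(\Delta) \geq \kappa$.

  For each~$k$, let $\Omega_{k}$~and~$\delta_{k}$ be given by
  Lemma~\ref{lem:improve} for $\epsilon = 1/k$.  We may assume that
  $\delta_{k} \leq 1/k$ and that $\Omega_{k}$~contains the first~$k$
  relators in some fixed enumeration.  From a sequence of tuples
  representing~$\pi_{0}$, select one tuple~$u^{(k)}$ for which the
  positive matrix
  \[
  D_{k} = \frac{100}{\delta_{k}^{2}} \sum_{w \in \Omega_{k}}
  \bigl| w(u^{(k)}) - 1 \bigr|^{2}
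  + k \bigl( \kappa - \Delta(u^{(k)}) \bigr)_{+}
  \]
  has $\tr D_{k} \leq 1$.  Here $|x|^{2} = x^{\ast}x$ and $x_{+}$~is
  the positive part of~$x$.  Such a tuple exists because the
  corresponding expression vanishes when evaluated in~$\pi_{0}$.  Let
  $p_{k}$~and~$R_{k}$ be given by Proposition~\ref{prop:selection} for
  $u^{(k)}$, $\epsilon = 1/k$ and~$D_{k}$.  By part~(ii) of that
  proposition,
  \begin{equation}
    \norm{(w(u^{(k)}) - 1)p_{k}}_{2}^{2} \leq \tfrac{1}{5}
    \delta_{k}^{2} \Tr p_{k} \qquad \text{for all $w \in \Omega_{k}$.}
    \label{eq:regular}
  \end{equation}
  Together with part~(i), this shows that Lemma~\ref{lem:restrict}
  applies.  We obtain a model~$\pi$ in $\M = \prod_{\U}
  p_{k}M_{d_{k}}p_{k}$.  Part~(ii) also shows that the bounded sequence
  $p_{k}(\kappa - \Delta(u^{(k)}))_{+}p_{k}$ represents~$0$ in~$\M$.
  Therefore $\pi(\Delta) \geq \kappa$.

  We claim that $\pi(G)' \cap \M$ contains no projection of
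  trace~$1/2$.  Suppose that it contains one, represented by
  projections $f_{k} \leq p_{k}$.  By part~(iii), we can choose
  $e_{k}$~to be either $f_{k}$ or $p_{k} - f_{k}$ so that
  $\Tr(e_{k}R_{k}) \geq \frac{1}{3} \Tr e_{k}$.  Then $\Tr e_{k} / \Tr
  p_{k} \to 1/2$.  Moreover $\norm{[u_{s}^{(k)},e_{k}]}_{2} /
  \norm{p_{k}}_{2} \to 0$, because
  \[
  \norm{[u_{s}^{(k)},e_{k}]}_{2} \leq
  \norm{[p_{k}u_{s}^{(k)}p_{k},f_{k}]}_{2} +
  2\norm{[u_{s}^{(k)},p_{k}]}_{2}.
  \]
  So we may fix~$k$ for which $e = e_{k}$ is $\gamma$-invariant and
  $0.4 \Tr p_{k} \leq \Tr e \leq 0.6 \Tr p_{k}$.  Since $e \leq p_{k}$,
  it follows from~\eqref{eq:regular} that $\norm{(w(u^{(k)}) - 1)e}_{2}
  \leq \delta_{k} \norm{e}_{2}$ for all $w \in \Omega_{k}$.
  Lemma~\ref{lem:improve} now supplies a $(1/k)$-invariant
  projection~$e'$ with $\norm{e - e'}_{2} \leq \norm{e}_{2}/10$.  Then
  \[
  \Tr e' \leq 1.21 \Tr e < \Tr p_{k},
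  \]
  whereas
  \[
  \Tr(e'R_{k}) = \norm{R_{k}^{1/2}e'}_{2}^{2}
  \geq \Bigl( \frac{1}{\sqrt{3}} - \frac{1}{10} \Bigr)^{2} \Tr e
  \geq 0.22 \Tr e > \tfrac{1}{10} \Tr e'.
  \]
  This contradicts part~(iv) and proves the claim.

  A tracial von Neumann algebra with no minimal projection has
  projections of every trace in~$[0,1]$.  Hence $\pi(G)' \cap \M$ has a
  minimal projection~$z$.  The model $g \mapsto \pi(g)z$ in~$z\M z$ has
  commutant $z(\pi(G)' \cap \M)z = \mathbb{C}z$, so it is irreducible.
  It is non-trivial because $\pi(\Delta)z \geq \kappa z$.
\end{proof}

\section{Commutants of compressed subgroups}
\label{sec:commutants}

In this section we prove Theorem~\ref{thm:commutant}.  Let $G$,~$H$
and~$\pi$ be as in its statement, with $\M = \prod_{\U} M_{d_{k}}$.
The symbols $S$,~$\mu$ and~$\kappa$ now refer to the group~$H$.  For
each $s \in S$, fix unitaries~$s_{k}$ representing~$\pi(s)$, and let
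\[
\Phi_{k}(x) = \frac{x}{2} + \frac{1}{4|S|} \sum_{s \in S}
(s_{k}xs_{k}^{\ast} + s_{k}^{\ast}xs_{k})
\qquad \text{for $x \in M_{d_{k}}$.}
\]
As an operator on the Hilbert space~$M_{d_{k}}$, this is self-adjoint
with spectrum in~$[0,1]$.

We shall use the following \emph{diagonal principle}.  If $f(T,k) \geq
0$ and $\lim_{T \to \infty} \lim_{k} f(T,k) = 0$, then there are
integers~$T_{k}$ with $f(T_{k},k) \to 0$.  Indeed, one may take
$T_{k}$~to minimise~$f(T,k)$ over $1 \leq T \leq k$.

\paragraph{Families of matrices:} A \emph{family} in~$M_{d}$ is a
sequence $\xi = (\xi_{i})_{i \geq 1}$ of matrices, all but finitely
many of which are zero.  Operations on matrices are applied to families
term by term, and $\xi \sqcup \eta$ is the family obtained by
interleaving $\xi$~and~$\eta$.  Define the \emph{norm} and the
\emph{density} of a family by
\[
\norm{\xi}^{2} = \sum_{i} \tr(\xi_{i}^{\ast}\xi_{i})
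\qquad\text{and}\qquad
m(\xi) = \frac{1}{2} \sum_{i} (\xi_{i}\xi_{i}^{\ast} +
\xi_{i}^{\ast}\xi_{i}).
\]
Thus $\tr m(\xi) = \norm{\xi}^{2}$.  We call~$\xi$
\emph{$\lambda$-thin} if
\[
\sum_{i} |\tr(\xi_{i}^{\ast}z)|^{2} \leq \lambda \tr(z^{\ast}z)
\qquad\text{for all $z \in M_{d}$.}
\]
If a $\lambda$-thin family lies in a subspace of dimension~$r$, then
summing over an orthonormal basis gives $\norm{\xi}^{2} \leq \lambda
r$.  Thin families of large norm thus witness large dimension, and they
will play the part of dimension in our argument.

We need four elementary properties.
\begin{enumerate}
  \renewcommand{\theenumi}{(\alph{enumi})}
\item If $\xi$~is $\lambda$-thin and $A$~is a linear operator on the
  Hilbert space~$M_{d}$, then
  \[
  \sum_{i} |\tr((A\xi_{i})^{\ast}z)|^{2} \leq
  \lambda \tr \bigl( (A^{\ast}z)^{\ast}(A^{\ast}z) \bigr).
  \]
  In particular, $A\xi$~is $\lambda$-thin when $A$~is a contraction.
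  The family~$\xi^{\ast}$ is also $\lambda$-thin.
\item $m(\Phi_{k}\xi) \leq \Phi_{k}(m(\xi))$, since $\Phi_{k}$~is an
  average of unitary conjugations.
\item $\norm{x\xi}^{2}$ and~$\norm{\xi x}^{2}$ are at most
  $2\norm{m(\xi)}_{\infty} \tr(x^{\ast}x)$ for each matrix~$x$.
\item $\tr |m(\xi) - m(\eta)| \leq \norm{\xi - \eta} \, (\norm{\xi} +
  \norm{\eta})$, by H\"{o}lder's inequality.
\end{enumerate}

Call a sequence $\xi = (\xi^{(k)})$ of families in the
algebras~$M_{d_{k}}$ \emph{bounded} if $\sup_{k}
\norm{m(\xi^{(k)})}_{\infty} < \infty$.  The bounded sequences form a
vector space, which is closed under left and right multiplication by
bounded sequences of matrices.  Give it the seminorm $\norm{\xi} = \lim
\norm{\xi^{(k)}}$, factor out the null vectors and complete, to obtain
a Hilbert space~$\Hil$.  By~(c), the algebra~$\M$ acts on~$\Hil$ on
both sides.  Hence
\[
g \cdot \xi = \pi(g) \, \xi \, \pi(g)^{\ast}
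\]
is a unitary representation of~$G$, in which $\mu$~acts on bounded
sequences through the operators~$\Phi_{k}$.  A bounded sequence has a
density $m(\xi) = (m(\xi^{(k)})) \in \M$.  By~(d), this depends only on
the vector that $\xi$~represents in~$\Hil$, and $m(g \cdot \xi) =
\pi(g)m(\xi)\pi(g)^{\ast}$.

Fix a sequence of numbers $\lambda_{k} > 0$, to be specified in
Lemma~\ref{lem:scale}.  A bounded sequence is \emph{thin} if
each~$\xi^{(k)}$ is $\lambda_{k}$-thin.  For a finitely generated
subgroup~$K$ of~$G$, define
\[
\D(K) = \{\, m(\xi) \mid \text{$\xi$ is bounded, thin and fixed by~$K$
  in~$\Hil$, and $m(\xi) \leq 1$} \,\}.
\]

\begin{lemma}
  \label{lem:convex}
  \begin{enumerate}
  \item In the definition of~$\D(K)$, one may require that
    $m(\xi^{(k)}) \leq 1$ for every~$k$.
  \item $\D(K)$~is a non-empty convex subset of $\pi(K)' \cap \M$ that
    is complete in~$\norm{\cdot}_{\tau}$.
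  \item $\D(K^{g}) = \pi(g)^{\ast} \D(K) \pi(g)$ for $g \in G$, and
    $\D(K) \subseteq \D(L)$ when $L \leq K$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (i)~Let $h_{k} = \max(1,m(\xi^{(k)}))^{-1/2}$, defined by functional
  calculus.  Since $m(\xi) \leq 1$, the sequence~$(h_{k})$
  represents~$1$ in~$\M$.  So the families $h_{k}\xi^{(k)}h_{k}$
  represent the same vector as~$\xi$.  They are $\lambda_{k}$-thin
  by~(a), and have density at most $h_{k}m(\xi^{(k)})h_{k} \leq 1$.

  (ii)~The set contains~$0$, and the density of a $K$-fixed vector
  commutes with~$\pi(K)$.  It is convex because $\sqrt{\alpha}\,\xi
  \sqcup \sqrt{1-\alpha}\,\eta$ is thin whenever $\xi$~and~$\eta$ are,
  and has density $\alpha m(\xi) + (1-\alpha)m(\eta)$.  A Cauchy
  sequence~$m(\xi_{T})$ in~$\D(K)$ has a limit $m = (m_{k})$ in~$\M$.
  Choose the~$\xi_{T}$ as in~(i).  Let $f(T,k)$~be the normalised
  Hilbert--Schmidt distance from $m(\xi_{T}^{(k)})$ to~$m_{k}$, plus
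  the distances that $\xi_{T}^{(k)}$~is moved under conjugation by
  fixed representatives of the generators of~$K$.  The diagonal
  principle gives a sequence~$(\xi_{T_{k}}^{(k)})$ showing that $m \in
  \D(K)$.

  (iii)~This is immediate from the definition, since conjugation by
  unitaries preserves thinness.
\end{proof}

Property~(T) for~$H$ is used to choose the scale~$\lambda_{k}$.

\begin{lemma}
  \label{lem:scale}
  The numbers~$\lambda_{k}$ can be chosen so that $\D(H) \neq \{0\}$
  and $\tau(m) \leq 1/2$ for every $m \in \D(H)$.
\end{lemma}

\begin{proof}
  Let $\varphi_{k}(\lambda)$~be the supremum of~$\norm{\xi}^{2}$ over
  all $\lambda$-thin families~$\xi$ in~$M_{d_{k}}$ such that
  \begin{equation}
    m(\xi) \leq 1 \qquad\text{and}\qquad
    \norm{s_{k}\xi s_{k}^{\ast} - \xi} \leq \sqrt{\kappa}/2
    \quad\text{for all $s \in S$.}
    \label{eq:candidates}
  \end{equation}
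  The family consisting of the identity matrix shows that
  $\varphi_{k}(1) = 1$.  Dividing a family by~$\sqrt{2}$ shows that
  $\varphi_{k}(\lambda/2) \geq \varphi_{k}(\lambda)/2$.  Also
  $\varphi_{k}(\lambda) \leq \lambda d_{k}^{2}$.  So there is a first
  term~$\lambda_{k}$ of the sequence $1$,~$1/2$, $1/4$,~\dots\ with
  $\varphi_{k}(\lambda_{k}) \leq 1/2$, and it satisfies
  \[
  1/4 < \varphi_{k}(\lambda_{k}) \leq 1/2.
  \]

  An $H$-fixed sequence as in Lemma~\ref{lem:convex}(i)
  satisfies~\eqref{eq:candidates} for most~$k$.  Hence $\tau(m) \leq
  1/2$ for all $m \in \D(H)$.

  On the other hand, choose $\lambda_{k}$-thin families~$\xi^{(k)}$
  that satisfy~\eqref{eq:candidates} and have norm greater than~$1/2$.
  Let $P$~be the projection of~$\Hil$ onto its $H$-fixed vectors.
  By~\eqref{eq:T}, $\norm{\xi - P\xi} \leq 1/4$, so $P\xi \neq 0$.
  Since $\mu^{T}\xi \to P\xi$, the diagonal principle gives
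  integers~$T_{k}$ such that the sequence
  $(\Phi_{k}^{T_{k}}\xi^{(k)})$ is $H$-fixed and has
  norm~$\norm{P\xi}$.  By (a)~and~(b), it is thin and has density at
  most~$1$.  Its density is therefore a non-zero element of~$\D(H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:commutant}]
  Choose the~$\lambda_{k}$ as in Lemma~\ref{lem:scale}.  By
  Lemma~\ref{lem:convex}(ii), there is a unique element~$m$ of~$\D(H)$
  nearest to~$1$ in~$\norm{\cdot}_{\tau}$.

  Let $t$~compress~$H$.  By Lemma~\ref{lem:convex}(iii), the unique
  element of~$\D(H^{t})$ nearest to~$1$ is $\pi(t)^{\ast}m\pi(t)$.  But
  $m$~also belongs to~$\D(H^{t})$ and is at the same distance from~$1$.
  Hence $m$~commutes with~$\pi(t)$.  Such elements~$t$ generate~$G$
  and $\pi$~is irreducible, so $m$~is a scalar~$c$.  A non-zero element
  of~$\D(H)$ is nearer to~$1$ than $0$~is, so Lemma~\ref{lem:scale}
  gives
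  \[
  0 < c \leq 1/2.
  \]
  Furthermore, for each~$t$ that compresses~$H$, the distance from~$1$
  to~$\D(H^{t})$ is exactly $1 - c$.

  Fix such a~$t$.  Put $\mathcal{N} = \pi(H)' \cap \M$ and
  $\mathcal{N}_{t} = \pi(H^{t})' \cap \M$, so that
  \[
  \mathcal{N} \subseteq \mathcal{N}_{t} =
  \pi(t)^{\ast}\mathcal{N}\pi(t).
  \]
  It suffices to show that equality holds.  Suppose instead that there
  is $y \in \mathcal{N}_{t} \setminus \mathcal{N}$.  Let $H$~act on~$\M$
  by conjugation.  The elements $\mu^{T} \cdot y$ are bounded in
  operator norm and converge in~$\norm{\cdot}_{\tau}$ to an element
  of~$\mathcal{N}$.  After subtracting this limit from~$y$ and
  rescaling, we may assume that
  \[
  0 \neq y \in \mathcal{N}_{t}, \qquad \norm{y}_{\infty} \leq 1,
  \qquad \lim_{T \to \infty} \norm{\mu^{T} \cdot y}_{\tau} = 0.
  \]
  Represent~$y$ by a sequence of contractions.

  Let $\xi$~be a bounded, thin, $H$-fixed sequence with $m(\xi) = c$.
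  Replacing it by $(\xi \sqcup \xi^{\ast})/\sqrt{2}$, we may assume
  that the two sums $\sum_{i} \xi_{i}\xi_{i}^{\ast}$ and $\sum_{i}
  \xi_{i}^{\ast}\xi_{i}$ both represent~$c$.  Put $\eta = \xi y$.  This
  sequence is bounded, thin by~(a), and fixed by~$H^{t}$.  It satisfies
  \begin{equation}
    m(\eta) \leq c \qquad\text{and}\qquad
    \tau(m(\eta)) = c \norm{y}_{\tau}^{2} > 0.
    \label{eq:gain}
  \end{equation}
  As $\xi$~is fixed by~$H$, we have $\mu^{T}\xi = \xi$ and $\mu^{T}\eta
  = \xi(\mu^{T} \cdot y)$ in~$\Hil$.  The latter tends to~$0$ by~(c).
  By the diagonal principle, there are integers~$T_{k}$ such that the
  operators $A_{k} = \Phi_{k}^{T_{k}}$ satisfy
  \[
  \norm{A_{k}\xi^{(k)} - \xi^{(k)}} \to 0 \qquad\text{and}\qquad
  \norm{A_{k}\eta^{(k)}} \to 0.
  \]
  Now define
  \[
  \zeta^{(k)} = A_{k}\xi^{(k)} \sqcup (1 - A_{k})\eta^{(k)}.
  \]
  The sequence~$\zeta$ is bounded by~(b).  It represents the same vector
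  as $\xi \sqcup \eta$, so it is fixed by~$H^{t}$ and has density $c +
  m(\eta) \leq 2c \leq 1$.  It is also thin.  Indeed, $0 \leq A_{k}
  \leq 1$ implies that $A_{k}^{2} + (1 - A_{k})^{2} \leq 1$, so
  (a)~gives
  \[
  \sum_{i} \bigl| \tr \bigl( (\zeta_{i}^{(k)})^{\ast}z \bigr)
  \bigr|^{2} \leq \frac{\lambda_{k}}{d_{k}} \bigl(
  \norm{A_{k}z}_{2}^{2} + \norm{(1 - A_{k})z}_{2}^{2} \bigr) \leq
  \lambda_{k} \tr(z^{\ast}z).
  \]
  Therefore $c + m(\eta) \in \D(H^{t})$.  By~\eqref{eq:gain}, the
  element $1 - c - m(\eta)$ lies between $0$~and $1 - c$ and is not
  equal to $1 - c$.  Its $\norm{\cdot}_{\tau}$-norm is thus less than
  $1 - c$, which is a contradiction.  Hence $\mathcal{N}_{t} =
  \mathcal{N}$, as required.
\end{proof}

\section{Models of~\boldmath$nV$}
\label{sec:nV}

For a clopen subset~$X$ of~$\Cant^{n}$, write~$nV(X)$ for the subgroup
of elements of~$nV$ that fix every point outside~$X$.  Then $nV(X)^{g}
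= nV(Xg)$ for all $g \in nV$.  Put
\[
H = nV(\Gamma(\bm{0}_{1})) \qquad\text{and}\qquad
K = nV(\Gamma(\bm{1}_{1})).
\]
These subgroups commute with each other, and both are isomorphic
to~$nV$.

\begin{lemma}
  \label{lem:generation}
  The group~$nV$ is generated by the elements that compress~$H$.
\end{lemma}

\begin{proof}
  Let $L$~be the subgroup generated by these elements.  It contains
  every element that maps~$\Gamma(\bm{0}_{1})$ into itself.  In
  particular, it contains $H$,~$K$ and the two elements that replace
  prefixes in the first coordinate according to the rules
  \[
  t_{0} \colon \; 0 \mapsto 00, \;\; 10 \mapsto 01, \;\; 11 \mapsto 1
  \qquad\text{and}\qquad
  t_{1} \colon \; 0 \mapsto 01, \;\; 10 \mapsto 00, \;\; 11 \mapsto 1.
  \]
  So $L$~contains $H$,~$K^{t_{0}}$ and~$K^{t_{1}}$.  These are the
  three groups~$nV(X)$ for which $X$~is the union of two of the sets
  $\Gamma(\bm{00}_{1})$,~$\Gamma(\bm{01}_{1})$
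  and~$\Gamma(\bm{1}_{1})$.

  The group~$nV$ is generated by transpositions; see~\cite{Brin-baker}
  or~\cite[Theorem~1.1]{Quick}.  By splitting the first coordinate,
  each transposition can be written as a product of
  transpositions~$\swap{\bm{\alpha}}{\bm{\beta}}$ in which the words
  $\alpha_{1}$~and~$\beta_{1}$ have length at least~$2$.  The support
  of such a transposition meets at most two of the three sets above, so
  it belongs to~$L$.  Hence $L = nV$.
\end{proof}

The following observation converts the absence of models into a linear
inequality.

\begin{lemma}
  \label{lem:linear}
  Let $G = \langle S \mid \mathcal{R} \rangle$ be a finitely presented
  group with property~(T), all of whose models are trivial.  Then there
  is a constant~$C$ such that \eqref{eq:main}~holds for every tuple.
\end{lemma}

\begin{proof}
  If not, there are tuples~$u^{(k)}$ such that $a_{k} = \max_{s}
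  \norm{u^{(k)}_{s} - 1}_{2}$ is non-zero and
  \begin{equation}
    \norm{w(u^{(k)}) - 1}_{2} / a_{k} \to 0
    \label{eq:smallerror}
  \end{equation}
  for every $w \in \mathcal{R}$.  Then \eqref{eq:smallerror}~holds for
  every relator~$w$, since a relator is a product of conjugates of
  elements of~$\mathcal{R}$ and their inverses.

  Let $F(S)$~act by left multiplication on the ultraproduct of the
  Hilbert spaces $(M_{d_{k}},\norm{\cdot}_{2})$.  The vectors
  \[
  b(g) = \bigl( (g(u^{(k)}) - 1)/a_{k} \bigr), \qquad g \in F(S),
  \]
  satisfy $b(gh) = b(g) + g\,b(h)$.  By~\eqref{eq:smallerror},
  $b$~vanishes on relators, and every relator fixes every~$b(g)$.  So
  the closed span of these vectors is a unitary representation of~$G$,
  and $b$~is a cocycle for~$G$.  Its projection onto the fixed vectors
  is a homomorphism from~$G$ to the additive group of a Hilbert space.
  This homomorphism is zero, because $G$~has finite abelianisation.
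  Consequently $\norm{\mu^{T}b(g)} \leq (1-\kappa)^{T} \norm{b(g)}$ for
  all $T$~and~$g$.

  Let $p_{k} = \chi_{\kappa/2}(\Delta(u^{(k)}))$.  For every
  matrix~$x$,
  \[
  \norm{(1 - p_{k})x}_{2} \leq (1 - \kappa/2)^{-T} \,
  \norm{\mu(u^{(k)})^{T}x}_{2}.
  \]
  Take $x = (g(u^{(k)}) - 1)/a_{k}$, pass to the limit in~$k$ and then
  let $T \to \infty$.  This gives
  \[
  \norm{(1 - p_{k})(g(u^{(k)}) - 1)}_{2} / a_{k} \to 0
  \qquad\text{for every $g \in F(S)$.}
  \]
  Applying this with $g = s$ and $g = s^{-1}$ shows that
  $\norm{[u_{s}^{(k)},p_{k}]}_{2} / a_{k} \to 0$.  It also shows that
  $\norm{p_{k}}_{2} \geq a_{k}/3$ for most~$k$, since
  $\norm{p_{k}(u_{s}^{(k)} - 1)}_{2} \leq 2\norm{p_{k}}_{2}$.
  Discarding the other values of~$k$, we may therefore apply
  Lemma~\ref{lem:restrict}.  It produces a model~$\pi$ of~$G$ with
  $\pi(\Delta) \geq \kappa/2$.  This model is non-trivial, contrary to
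  hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Suppose that $G = nV$ has property~(T) and has a non-trivial model.
  By Theorem~\ref{thm:irreducible}, it has a non-trivial irreducible
  model~$\pi$, in~$\M$ say.  Since $G$~is simple, $\pi$~is injective.

  The subgroup~$H$ is isomorphic to~$G$, so it too has property~(T).
  By Lemma~\ref{lem:generation} and Theorem~\ref{thm:commutant}, the
  algebra $\pi(H)' \cap \M$ is normalised by~$\pi(G)$.  This algebra
  contains~$\pi(K)$, and $K$~is conjugate to~$H$ by the
  transposition~$\swap{\bm{0}_{1}}{\bm{1}_{1}}$.  It therefore
  contains~$\pi(H)$.  Thus $\pi(H)$~is abelian, which is impossible as
  $\pi$~is injective.

  Hence every model of~$nV$ is trivial, and
  Inequality~\eqref{eq:main} follows from Lemma~\ref{lem:linear}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  For all sufficiently large~$n$, the group~$nV$ has property~(T)
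  by~\cite[Theorem~1.1]{FSS}.  By Theorem~\ref{thm:main} it then has no
  injective model, so it is not hyperlinear.  The statement about its
  von Neumann algebra is equivalent to this, as recalled in
  Section~\ref{sec:intro}.
\end{proof}

\end{document}
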